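# The classification of noncommutative tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all smooth noncommutative tori up to Morita equivalence and up to isomorphism, and all C\*-algebraic noncommutative tori up to isomorphism. No Diophantine or simplicity hypothesis is made. The first result answers a question of Rieffel and Schwarz. We also exhibit a five-dimensional noncommutative torus that is not isomorphic to its opposite algebra, and show that five is the least such dimension.

## 1. Introduction

Let $\mathcal T_n$ be the space of real skew-symmetric $n\times n$ matrices. For $\theta\in\mathcal T_n$, the noncommutative torus $A_\theta$ is the universal C\*-algebra generated by unitaries $U_x$, $x\in\mathbb Z^n$, with
$$U_xU_y=e^{\pi i\,x\cdot\theta y}U_{x+y}.$$
The smooth torus $A_\theta^\infty$ consists of the series $\sum a(x)U_x$ with rapidly decreasing coefficients.

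The group $SO(n,n|\mathbb Z)$ consists of the integer matrices of determinant one preserving the form $(y,x)\mapsto x\cdot y$ on $\mathbb R^n\oplus\mathbb R^n$. In block notation it acts by $g\theta=(g_{11}\theta+g_{12})(g_{21}\theta+g_{22})^{-1}$, whenever the inverse exists.

### Previous results

There are four classification problems: smooth algebras or C\*-algebras, up to Morita equivalence or isomorphism. The case $n=2$ goes back to [PV, R1]. For general $n$, the best results I know of are the following.

* **C\*-algebras, Morita equivalence.** This was solved by Phillips [P] in the simple case and by Elliott and Li [EL2] in general.
* **Smooth algebras, Morita equivalence.** Matrices in the same $SO(n,n|\mathbb Z)$-orbit give Morita equivalent algebras [RS, Li]. Rieffel and Schwarz [RS] asked whether the converse holds. Schwarz [S] proved it for bimodules with a compatible constant curvature connection. Elliott and Li [EL1] proved it under a Diophantine condition on $\theta$. That condition defines a set of full measure, but a meagre one.
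* **Smooth algebras, isomorphism.** This was solved for rational $\theta$ in [DEKR], and for simple tori satisfying the Diophantine condition in [CEGJ]. Further partial results are in [BCEN].
* **C\*-algebras, isomorphism.** This was solved for rational $\theta$ in [DEKR] (see also [Ch]) and for simple tori in [P]. Whether every $A_\theta$ is isomorphic to its opposite algebra is recorded in [EL2] as a long-standing open question.

### New results

We solve the three remaining problems. Let $\eta\in\mathcal T_l$ and $\theta\in\mathcal T_n$ be arbitrary, with $l,n\ge2$.

**Theorem A.** *The complex algebras $A^\infty_\eta$ and $A^\infty_\theta$ are Morita equivalent if and only if $l=n$ and $\theta=g\eta$ for some $g\in SO(n,n|\mathbb Z)$.*

**Theorem B.** *The complex algebras $A^\infty_\eta$ and $A^\infty_\theta$ are isomorphic if and only if $l=n$ and $\varphi^t\theta\varphi-\eta\in M_n(\mathbb Z)$ for some $\varphi\in GL_n(\mathbb Z)$.*

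Write $\Lambda_n=\Lambda\mathbb C^n$. Let $\iota_y$ be contraction with $y$ for the standard bilinear form, and let $\iota_j=\iota_{e_j}$. Put
$$E_\theta=\exp\Big(\sum_{j<k}\theta_{jk}\iota_j\iota_k\Big),\qquad L_\theta=E_\theta(\Lambda\mathbb Z^n),\qquad H_\theta=\{h\in\mathbb Z^n:\theta h\in\mathbb Z^n\}.$$
The lattice $L_\theta$ is stable under $h\wedge$ for $h\in H_\theta$.

**Theorem C.** *The C\*-algebras $A_\eta$ and $A_\theta$ are isomorphic if and only if there are group isomorphisms $T:L_\eta\to L_\theta$ and $\varphi:H_\eta\to H_\theta$ such that*

1. *$T$ preserves parity and the term of degree zero, and $T1=1$;*
2. *$T(h\wedge\omega)=\varphi(h)\wedge T\omega$ for all $h\in H_\eta$ and $\omega\in L_\eta$.*

In intrinsic terms, the complete invariant is $K_*(A_\theta)$ with its unit class and trace, as a module over the K-theory of the centre.

**Theorem D.** *Let $\theta\in\mathcal T_5$ have $\theta_{45}$ irrational,*
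$$\theta_{12}=3^{-3},\quad\theta_{13}=3^{-2},\quad\theta_{23}=3^{-1},\quad\theta_{14}=3^{-6},\quad\theta_{25}=3^{-4},$$
*and all other entries above the diagonal zero. Then $A_\theta\not\cong A_\theta^{\rm op}$. Every noncommutative torus of dimension at most four is isomorphic to its opposite as a C\*-algebra.*

### Method

The proof in [EL1] corrects a connection by inner derivations until its curvature is constant. Without the Diophantine condition, small divisors make the correction diverge.

We show that the small divisors of any matrix have arbitrarily wide gaps. Cutting off in these gaps gives corrections of polynomial size, with errors smaller than every power of the cutoff. Modulo such errors the curvature becomes central. The Chern character does not depend on the connection, so this is enough to compute it exactly.

For Theorem C, the main step is to construct families of automorphisms of a simple torus, parametrised by an ordinary torus, with prescribed K-theory.

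## 2. The Chern character

The topology of $A^\infty_\theta$ is given by the submultiplicative norms $\|a\|_s=\sum\langle x\rangle^s|a(x)|$, where $\langle x\rangle=1+|x|$ and $|x|=\sum|x_j|$. Put
$$\tau(a)=a(0),\qquad \delta_jU_x=x_jU_x,\qquad \alpha_x=\operatorname{Ad}U_x,\qquad U_j=U_{e_j},\qquad\alpha_j=\alpha_{e_j}.$$
Each $\alpha_x$ is isometric for every norm. We extend these maps and norms coefficientwise to forms.

On $A_\theta^\infty\otimes\Lambda_n$ define the odd derivation $d(U_x\otimes\xi)=U_x\otimes x\wedge\xi$. Define also $G(U_x\otimes\xi)=(x\cdot x)^{-1}U_x\otimes\iota_x\xi$ for $x\neq0$, and $G(1\otimes\xi)=0$. Then $G$ is continuous, commutes with every $\alpha_j$, and satisfies
$$dG+Gd=1-\tau.\tag{1}$$

For an idempotent matrix $q$ over $A^\infty_\theta$, put
$$\omega_q=\operatorname{Tr}\big(q\exp(2\pi i\,q\,dq\,dq)\big),\qquad \operatorname{ch}[q]=\tau(\omega_q)\in\Lambda_n.$$
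This is Connes's Chern character [Co]. By the usual transgression formula, the curvature of any connection, Hermitian or not, may be used in place of $q\,dq\,dq$ to compute it.

We use three known results.

**(F1)** [E1] The map $\operatorname{ch}$ is an isomorphism from $K_0(A^\infty_\theta)=K_0(A_\theta)$ onto $L_\theta^{\rm even}$. All tracial states of $A_\theta$ agree on $K_0$, where they give the term of degree zero.

Other sign conventions replace $\theta$ by $-\theta$ in (F1). Doing so for both matrices changes none of our statements.

**(F2)** [EL1, §§2, 5] A Morita equivalence of smooth tori gives an algebra isomorphism $\psi:A^\infty_\eta\to pM_k(A^\infty_\theta)p$, where $p$ is a full projection. Every such $\psi$ is a homeomorphism.

**(F3)** [Li, Theorem 1.2] If $g\in SO(n,n|\mathbb Z)$ and $g\eta$ is defined, then $A_\eta^\infty$ and $A^\infty_{g\eta}$ are Morita equivalent.

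As in [EL1], we treat $K_1$ by adding a circle. We have $C^\infty(\mathbb T,A_\theta^\infty)=A^\infty_{\theta\oplus0}$, and its $K_0$-group is $K_0(A_\theta)\oplus K_1(A_\theta)$. Call the new basis vector $e_0$, and identify $\xi^{\rm even}+\xi^{\rm odd}\wedge e_0$ with $\xi^{\rm even}+\xi^{\rm odd}$. Then (F1) gives an isomorphism of $\mathbb Z/2$-graded groups
$$\operatorname{ch}:K_*(A_\theta)\longrightarrow L_\theta .$$
Applied pointwise on the circle, a map $\psi$ as in (F2) is again an isomorphism onto a full corner. It therefore induces an isomorphism $\psi_*$ on $K_*$.

**Lemma 2.1.** *The form $\omega_q-\operatorname{ch}[q]$ lies in the sum of the ranges of $d,1-\alpha_1,\dots,1-\alpha_n$.*

*Proof.* First, every commutator in $A_\theta^\infty$ lies in $\sum_j(1-\alpha_j)A^\infty_\theta$. Indeed,
$$[b,b']=\sum_x b(x)(\alpha_x-1)(b'U_x).$$
By telescoping, $\alpha_x-1=\sum_j(1-\alpha_j)S_{j,x}$, where $S_{j,x}$ is a signed sum of $|x_j|$ operators $\alpha_y$. The series $\sum_xb(x)S_{j,x}(b'U_x)$ converges in every norm.

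Next, $d\omega_q$ is a linear combination of the forms $\operatorname{Tr}\beta$ with $\beta=(dq)^{2i+1}$. The involution $\sigma=2q-1$ anticommutes with $\beta$, so $\beta=\frac12[\sigma,\sigma\beta]$. Thus $d\omega_q$ lies in the sum of the ranges of the $1-\alpha_j$, and so does $Gd\omega_q$. Now apply (1). ∎

## 3. The action of a smooth Morita equivalence on K-theory

Write $A=A_\theta^\infty$ and $B=A^\infty_\eta$. Identify $B$ with $pM_k(A)p$ by a map $\psi$ as in (F2). In this section $U_x,\alpha_j,\delta_j$ refer to $B$ unless stated otherwise.

On $\Omega=B\otimes\Lambda_n$, the calculus of $A$ gives
$$D\omega=p(d\omega)p,\qquad F=p\,dp\,dp,\qquad \operatorname{tr}=\tau_A\circ\operatorname{Tr}:\Omega\to\Lambda_n.$$
Here $D$ is a continuous odd derivation and $\operatorname{tr}$ is a continuous graded trace. They satisfy the standard identities
$$D^2=[F,\cdot\,],\qquad DF=0,\qquad\operatorname{tr}\circ D=0.\tag{2}$$
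Put $c_j=D(U_j)U_j^{-1}$. Define $\lambda>0$, $\Phi\in\Lambda^2\mathbb C^n$ and a linear map $\varphi:\mathbb C^l\to\mathbb C^n$ by
$$\lambda=\operatorname{tr}(p),\qquad \Phi=2\pi i\operatorname{tr}(F)/\lambda,\qquad\varphi(e_j)=\operatorname{tr}(c_j)/\lambda.$$

**Theorem 3.1.** *For every $u\in K_*(A_\eta)$,*
$$\operatorname{ch}(\psi_*u)=\lambda\,e^{\Phi}\wedge(\Lambda\varphi)(\operatorname{ch}u).$$

Adding a circle leaves $\lambda$ and $\Phi$ unchanged and extends $\varphi$ by $e_0\mapsto e_0$. Since $\eta$ and $\theta$ are arbitrary, it suffices to prove the theorem for $K_0$.

### Gaps between small divisors

Write $\alpha_jU_x=\chi_j(x)U_x$, so that $\chi_j(x)=e^{2\pi i(\eta x)_j}$. Let $\kappa(x)$ be the distance from $\eta x$ to $\mathbb Z^l$ in the sup norm. Then
$$4\kappa(x)\le\max_j|1-\chi_j(x)|\le2\pi\kappa(x).\tag{3}$$

**Lemma 3.2.** *Let $w:\mathbb Z^l\to[0,\infty)$ be rapidly decreasing and let $N\ge1$. There are arbitrarily large $\rho$ such that*
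$$\sum_{\kappa(x)<1/\rho}\kappa(x)w(x)\le\rho^{-N}.$$

*Proof.* Let $R$ be large. All implied constants below are independent of $R$. Put $b=N+2l+1$ and $R_i=R^{b^i}$ for $0\le i\le 2l+1$. Consider the decreasing sets
$$S_i=\{(x,y)\in\mathbb Z^{2l}:|x|\le R,\ |\eta x-y|_\infty<1/R_i\}.$$
Their elements have size $O(R)$. By counting dimensions, there is $i\le2l$ such that $S_i$ and $S_{i+1}$ have the same real span.

Choose a basis of this span from $S_{i+1}$. Apply Cramer's rule to a nonzero maximal minor of the basis, which is an integer. It shows that every element of $S_i$ has coordinates $O(R^{2l})$ in this basis.

Put $\rho=R_i$. Since $\eta x-y$ is linear in $(x,y)$, the conditions $|x|\le R$ and $\kappa(x)<1/\rho$ imply
$$\kappa(x)=O(R^{2l}\rho^{-b})=O(\rho^{-N-1}).$$
By rapid decrease, the terms with $|x|>R$ contribute $O(R^{-(N+1)b^{2l}})=O(\rho^{-N-1})$. So the whole sum is $O(\rho^{-N-1})$, and $\rho\ge R$. ∎

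### An asymptotic algebra

Let $c_j(x)\in\mathbb C^n$ be the Fourier coefficients of $c_j$. By Lemma 3.2, choose $\rho_m\ge m$ with
$$\sum_{\kappa(x)<1/\rho_m}\kappa(x)\langle x\rangle^m\sum_j|c_j(x)|\le\rho_m^{-m}.\tag{4}$$

We use a construction familiar from Colombeau's generalised functions [Col]. A sequence $(v_m)$ in a Fréchet space $V$ is *moderate* if each continuous seminorm of $v_m$ is $O(\rho_m^C)$ for some $C$. It is *negligible* if each is $O(\rho_m^{-C})$ for every $C$. Let $\widehat V$ be the space of moderate sequences modulo negligible ones.

Constant sequences embed $V$ in $\widehat V$, and continuous linear and bilinear maps extend termwise. In particular,
$$\widehat B=pM_k(\widehat A)p,\qquad\widehat\Omega=\widehat B\otimes\Lambda_n.$$
The identities (2) hold on $\widehat\Omega$, where $\operatorname{tr}$ takes values in $\widehat{\mathbb C}\otimes\Lambda_n$.

**Lemma 3.3.** *Let $z\in\widehat B$.*

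(a) *$z$ is central if and only if $\alpha_jz=z$ for all $j$.*

(b) *If $(1-\alpha_j)^2z=0$, then $(1-\alpha_j)z=0$.*

*The same statements hold for $\widehat A$ with its own generators.*

*Proof.* For $z,b\in B$, telescoping gives
$$\|[z,b]\|_s\le\|b\|_{s+1}\max_j\|(1-\alpha_j)z\|_s.$$
The Cauchy–Schwarz inequality for Fourier coefficients gives
$$\|(1-\alpha_j)z\|_s^2\le\|z\|_s\,\|(1-\alpha_j)^2z\|_s.$$
Apply these inequalities to representing sequences. ∎

Let $\mathcal Z=Z(\widehat B)\otimes\Lambda_n$, where $Z$ denotes the centre. Its elements are graded central in $\widehat\Omega$. It is stable under $D$, because derivations preserve centres.

**Lemma 3.4.** *The map $\lambda^{-1}\operatorname{tr}$ is multiplicative on $\{\zeta\in\mathcal Z:D\zeta=0\}$.*

*Proof.* The projection $p$ is full in $M_k(\widehat A)$, so $z\mapsto pz$ is an isomorphism from $Z(\widehat A)\otimes\Lambda_n$ onto $\mathcal Z$. It carries $d$ to $D$, since $p(dp)p=0$.

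By Lemma 3.3(a) for $A$, the operator $G$ of $A$ preserves $Z(\widehat A)\otimes\Lambda_n$. By (1), every closed $\zeta\in\mathcal Z$ therefore has the form $\zeta_0+Dy$, with $\zeta_0\in\widehat{\mathbb C}\otimes\Lambda_n$ and $y\in\mathcal Z$. Taking traces gives $\zeta_0=\lambda^{-1}\operatorname{tr}\zeta$. If $\zeta'$ is also closed, then
$$\operatorname{tr}(\zeta\zeta')=\zeta_0\operatorname{tr}\zeta'+\operatorname{tr}D(y\zeta')=\zeta_0\operatorname{tr}\zeta'.\qquad∎$$

### Proof of Theorem 3.1

**Step 1: changing the connection.** This step is a truncated version of the decomposition of derivations in [BEJ]. The map $c(x)=D(U_x)U_x^{-1}$ satisfies $c(x+y)=c(x)+\alpha_xc(y)$. Hence
$$(1-\alpha_i)c_j=(1-\alpha_j)c_i.\tag{5}$$
Choose an index $j(x)$ maximising $|1-\chi_j(x)|$, and put
$$a_m=\sum_{\kappa(x)\ge1/\rho_m}\frac{U_x\otimes c_{j(x)}(x)}{1-\chi_{j(x)}(x)},\qquad z_{j,m}=\sum_{\kappa(x)<1/\rho_m}U_x\otimes c_j(x).$$
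By (3), $\|a_m\|_s\le\rho_m\sum_j\|c_j\|_s$. Also $\|z_{j,m}\|_s\le\|c_j\|_s$. So these sequences define one-forms $a,z_j\in\widehat\Omega$. By (5),
$$z_{j,m}=c_j-(1-\alpha_j)a_m.\tag{6}$$
By (3) and (4), for $m\ge s$,
$$\varepsilon_{m,s}:=\max_{i,j}\|(1-\alpha_i)z_{j,m}\|_s\le2\pi\rho_m^{-m}.$$
Thus $z_j\in\mathcal Z$ by Lemma 3.3(a).

Subtract $a_m$ from the Grassmann connection on $pA^k$. The induced derivation and the curvature become
$$D_m=D-[a_m,\cdot\,],\qquad F_m=F-Da_m+a_m^2.$$
They define $D'$ and $F'$ on $\widehat\Omega$, which again satisfy (2). On $\mathcal Z$ we have $D'=D$.

**Step 2: a formula for $D'$.** By (6), $D_mU_j=z_{j,m}U_j$. The Leibniz rule expresses $D_m(U_x)U_x^{-1}$ as a sum containing, for each $j$, exactly $|x_j|$ terms $\operatorname{sgn}(x_j)\alpha_y(z_{j,m})$ with $|y|\le|x|$. Therefore
$$\Big\|D_m(U_x)U_x^{-1}-\sum_jx_jz_{j,m}\Big\|_s\le\langle x\rangle^2\varepsilon_{m,s}.$$
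Since $D_m$ is continuous, it follows that $\|D_mb-\sum_jz_{j,m}\delta_jb\|_s\le\varepsilon_{m,s}\|b\|_{s+2}$ for all $b\in B$. So in $\widehat\Omega$,
$$D'b=\sum_jz_j\,\delta_jb\qquad(b\in B).\tag{7}$$

**Step 3: the curvature is central.** The form $z_j$ is odd and graded central, so $z_j^2=0$. Hence
$$[F',U_j]=D'(z_jU_j)=(Dz_j)U_j.$$
This says that $(1-\alpha_j)F'=Dz_j$. The right side lies in $\mathcal Z$, so $(1-\alpha_j)^2F'=0$. Lemma 3.3 and (2) now give
$$F'\in\mathcal Z,\qquad Dz_j=0,\qquad DF'=0.\tag{8}$$
Since $\operatorname{tr}$ is a graded trace vanishing on the range of $D$, we also have
$$\operatorname{tr}F'=\operatorname{tr}F,\qquad\operatorname{tr}z_j=\operatorname{tr}c_j.\tag{9}$$

**Step 4: the Chern character.** Define a homomorphism of graded algebras $\Pi:B\otimes\Lambda_l\to\widehat\Omega$ by $\Pi(b)=b$ and $\Pi(e_j)=z_j$. Let $d$ now denote the differential of $B$ itself. By (7) and (8), $\Pi d=D'\Pi$. Put
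$$\Theta(\omega)=\operatorname{tr}\big(e^{2\pi iF'}\,\Pi\omega\big).$$
This map vanishes on the range of $d$, by (2). It also vanishes on the range of each $1-\alpha_j$, because $F'$ and the $z_i$ lie in $\mathcal Z$.

Let $q$ be an idempotent matrix over $B$. Compressing the $m$-th connection by $q$ gives a connection on the $A$-module representing $\psi_*[q]$. Its curvature is $qF_mq+q(D_mq)^2$. So for every $m$,
$$\operatorname{ch}(\psi_*[q])=\operatorname{tr}\operatorname{Tr}\Big(q\exp\big(2\pi i\,(qF_mq+q(D_mq)^2)\big)\Big).$$
The exponential is a finite sum, so we may pass to $\widehat\Omega$. As $F'$ is central, the right side becomes $\Theta(\omega_q)$. By Lemma 2.1 this equals $\Theta(\operatorname{ch}[q])$. By (8), Lemma 3.4 and (9),
$$\Theta(\operatorname{ch}[q])=\lambda e^\Phi\wedge(\Lambda\varphi)(\operatorname{ch}[q]).$$
This proves the required identity in $\widehat{\mathbb C}\otimes\Lambda_n$. Both of its sides are constant sequences, so it holds in $\Lambda_n$. ∎

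## 4. Proofs of Theorems A and B

The next lemma is the Clifford algebra argument of [S], in the form given in [EL1].

**Lemma 4.1.** *Let $\lambda\ne0$, let $\Phi\in\Lambda^2\mathbb C^n$, and let $\varphi:\mathbb C^l\to\mathbb C^n$ be linear. Suppose $T=\lambda e^\Phi\wedge\Lambda\varphi$ maps $L_\eta$ bijectively onto $L_\theta$. Then $l=n$ and $\theta=g\eta$ for some $g\in SO(n,n|\mathbb Z)$. If $\Phi=0$, then $\varphi\in GL_n(\mathbb Z)$ and $\varphi^t\theta\varphi-\eta\in M_n(\mathbb Z)$.*

*Proof.* Comparing ranks gives $l=n$. The lattices span $\Lambda_n$, so $T$ and $\varphi$ are invertible. The operator $W=E_\theta^{-1}TE_\eta$ is an automorphism of $\Lambda\mathbb Z^n$.

For $(y,x)\in\mathbb C^{2n}$, put $\gamma(y,x)=(x\wedge)-\iota_y$. Then $\gamma(y,x)^2=-x\cdot y$. Conjugation by $E_\theta$, by $e^\Phi\wedge$ and by $\Lambda\varphi$ acts on these operators, respectively, by
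$$(y,x)\mapsto(y-\theta x,x),\qquad(y,x)\mapsto(y,x+\iota_y\Phi),\qquad(y,x)\mapsto(\varphi^{-t}y,\varphi x).$$
Each of these maps preserves $x\cdot y$ and has determinant one. Hence $W\gamma(v)W^{-1}=\gamma(gv)$ for some $g\in SO(n,n|\mathbb C)$.

Testing on $1,e_1,\dots,e_n$ shows that $\gamma(v)$ preserves $\Lambda\mathbb Z^n$ exactly when $v\in\mathbb Z^{2n}$. So $g$ is integral. The formulas give $g(\eta x,x)=(\theta\varphi x,\varphi x)$. This says that $g_{21}\eta+g_{22}=\varphi$ and $g\eta=\theta$.

If $\Phi=0$, then $g(y,x)=(\varphi^{-t}(y-\eta x)+\theta\varphi x,\ \varphi x)$. Thus $\varphi$, $\varphi^{-t}$ and $\theta\varphi-\varphi^{-t}\eta$ are integral, which gives the last assertion. ∎

*Proof of Theorem A.* Necessity follows from (F1), (F2), Theorem 3.1 and Lemma 4.1. Sufficiency is (F3). ∎

*Proof of Theorem B.* For an isomorphism we have $p=1$, so $F=0$ and $\Phi=0$. Theorem 3.1 and Lemma 4.1 give the required $\varphi$. Conversely, given $\varphi$, the assignment $U_j\mapsto U_{\varphi e_j}$ respects the commutation relations. It sends each $U_x$ to a unimodular multiple of $U_{\varphi x}$, so it is a \*-isomorphism of the smooth algebras and of their completions. ∎

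## 5. The C\*-algebras

### Necessity in Theorem C

The centre of $A_\theta$ is generated by the $U_h$ with $h\in H_\theta$. It is isomorphic to $C(\mathbb T^\nu)$, where $\nu=\operatorname{rank}H_\theta$. The group of components of its unitary group is $H_\theta$, and its K-theory ring is $\Lambda H_\theta$. This ring acts on $K_*(A_\theta)$, naturally with respect to isomorphisms and Morita equivalences.

**Lemma 5.1.** *Under $\operatorname{ch}$, the class $[U_h]$ acts as $\pm h\wedge$. The sign depends only on conventions and on the parity of the class acted on.*

*Proof.* Let $\mathcal L$ be a line bundle of degree one on $\mathbb T^2$, with a constant curvature connection. Given central monomials $U_h,U_{h'}$ in any noncommutative torus, pull $\mathcal L$ back to the spectrum of the centre along $(U_h,U_{h'})$. Tensoring a projective module with this bundle adds a scalar two-form to its curvature. With a suitable orientation of $\mathbb T^2$, it multiplies $\operatorname{ch}$ by $1+h\wedge h'$. Thus $[\mathcal L]-1$ acts by $h\wedge h'$.

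Multiplication by $[U_h]$ from $K_i$ to $K_{i+1}$ is this operation with $U_{h'}$ a new circle variable. The Bott isomorphism $K_0\to K_2$ is this operation with two new circle variables. The assertion follows. ∎

An isomorphism $A_\eta\to A_\theta$ induces a map $T$ on K-theory and a map $\varphi$ on components of central unitaries. Condition 1 follows from (F1). Condition 2 follows from Lemma 5.1; the signs cancel because $T$ preserves parity.

### The rational part

Let $S_\theta=\mathbb Z^n\cap\mathbb QH_\theta$. This is a direct summand of $\mathbb Z^n$.

**Lemma 5.2.** *If $(T,\varphi)$ is as in Theorem C, then $\varphi$ extends to an isomorphism $S_\eta\to S_\theta$ satisfying*
$$\varphi x\cdot\theta\varphi y\equiv x\cdot\eta y\pmod{\mathbb Z}\qquad(x,y\in S_\eta).$$

*Proof.* Extend $T$ and $\varphi$ complex linearly. Since $T1=1$, condition 2 shows that $T$ restricts to $\Lambda\varphi:\Lambda(\mathbb CH_\eta)\to\Lambda(\mathbb CH_\theta)$.

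The operators $E_\theta^{\pm1}$ preserve $\Lambda(\mathbb CH_\theta)$. Therefore $L_\theta\cap\Lambda(\mathbb CH_\theta)=E_\theta(\Lambda S_\theta)$, which is the lattice $L$ of the form $\theta|_{S_\theta}$. The same holds for $\eta$. Apply Lemma 4.1, with $\Phi=0$, to the two restricted forms. ∎

### Sufficiency in Theorem C

Let $(T,\varphi)$ be given. Then $l=n$ and $\operatorname{rank}H_\eta=\operatorname{rank}H_\theta=\nu$. If $\nu=n$, Lemma 5.2 and the proof of Theorem B give $A_\eta\cong A_\theta$. So assume $\nu<n$, which means that neither matrix is rational.

We need four more known results. Here $\mathcal K$ denotes the compact operators.

**(F4)** [EL2, Theorem 3.1] $A_\theta$ is strongly Morita equivalent to $C(\mathbb T^\nu)\otimes A_\vartheta$, where $\vartheta\in\mathcal T_{n-\nu}$ and $A_\vartheta$ is simple. In particular, $\nu<n$ implies $n-\nu\ge2$.

**(F5)** [R2, Theorems 6.1 and 7.1] For a nonrational torus, the nonzero positive elements of $K_0$ are those of positive trace, and projections with equal $K_0$-classes are equivalent.

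**(F6)** Simple noncommutative tori are AT algebras of real rank zero [P]. For stable simple AT algebras of real rank zero, an order isomorphism of the $K_0$-groups together with any isomorphism of the $K_1$-groups is induced by an isomorphism of the algebras [E2].

**(F7)** [Rd] A simple dimension group with underlying group $\mathbb Z^r$ and a unique state is an ordered inductive limit $\varinjlim(\mathbb Z^r,N_i)$, with nonnegative matrices $N_i\in GL_r(\mathbb Z)$.

Put
$$X=\mathbb T^\nu,\qquad Q=A_\vartheta\otimes\mathcal K,\qquad M=M_0\oplus M_1=K_*(Q),\qquad R=K^*(X)=\Lambda H^1(X;\mathbb Z).$$
Let $I\subset R$ be the ideal of elements without constant term. By the Künneth formula, $K_*(C(X,Q))=R\otimes M$. Evaluation at a point of $X$ is reduction modulo $I$.

**Proposition 5.3.** *Every even $R$-linear automorphism of $R\otimes M$ that is the identity modulo $I$ is induced by a $C(X)$-linear automorphism of $C(X,Q)$.*

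We prove this in Section 6. Granting it, we finish the proof of Theorem C.

By (F4), $A_\theta\cong pC(X,Q)p$ and $A_\eta\cong p'C(X,Q')p'$ for full projections $p,p'$, where $Q'$ is defined from $\eta$ in the same way. After reparametrising one copy of $X$ by a group automorphism, we may assume that $\varphi$ is the identity of $H^1(X;\mathbb Z)$. By Lemma 5.1, $T$ is then $R$-linear, and $T[p']=[p]$.

Modulo $I$, the map $T$ gives an isomorphism $K_*(Q')\to K_*(Q)$. By (F1), the normalised traces on $K_0$ may be computed in a single fibre. So this isomorphism multiplies the trace by a positive constant, and by (F5) it is an order isomorphism. Use (F6) to identify $Q'$ with $Q$ accordingly. Now $T$ is the identity modulo $I$.

By Proposition 5.3, $T=\beta_*$ for an automorphism $\beta$ of $C(X,Q)$. Then $[\beta(p')]=[p]$. Since $C(X)\otimes A_\vartheta$ is a nonrational torus, (F5) shows that $\beta(p')$ and $p$ are equivalent. Their corners are isomorphic, so $A_\eta\cong A_\theta$. ∎

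## 6. Proof of Proposition 5.3

Both $M_0$ and $M_1$ are free of rank $r=2^{n-\nu-1}\ge2$. Regard $R\otimes M$ as a right $R$-module using graded commutativity. The automorphisms in question are then the block matrices
$$\begin{pmatrix}a&b\\c&a'\end{pmatrix},\qquad a,a'\in1+M_r(I^{\rm even}),\quad b,c\in M_r(R^{\rm odd}).$$
Let $\mathcal P$ be the subgroup of those induced by $C(X)$-linear automorphisms.

**Step 1: two models of $Q$.** By (F1) and (F5), $M_0$ is strictly ordered by a trace with dense range. It is therefore a noncyclic simple dimension group with a unique state. Choose matrices $N_i$ as in (F7). After telescoping, their entries may be taken as large as we wish. So we can write
$$N_i=1+\sum_{\zeta^{2^i}=1}N_{i,\zeta},$$
where the integer matrices $N_{i,\zeta}$ have all entries at least $2^i(\nu+1)$ and, for fixed $i$, differ from each other entrywise by at most one.

Let $Y=\mathbb T\times\{1,\dots,r\}$. Identify matrix algebras over $\mathcal K$ with $\mathcal K$, and define endomorphisms of $C(Y)\otimes\mathcal K$ by
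$$\mu_i(f)(z,j)=f(z,j)\oplus\bigoplus_{\zeta,k}f(\zeta,k)^{\oplus N_{i,\zeta}(j,k)},$$
$$\mu_i'(f)(z,j)=f(z,j)\oplus\bigoplus_{\zeta,k}f(\zeta z,k)^{\oplus N_{i,\zeta}(j,k)}.$$
The two inductive limits are the stabilisations of the unital AT algebras defined by the same formulas.

Both are simple. Indeed, the roots of unity become dense, so the image of a nonzero element eventually vanishes nowhere.

In both unital systems, the normalised trace of the image of a fixed element becomes asymptotically constant on each circle. For $\mu_i$, this is because the proportion of nonconstant summands tends to zero. For $\mu_i'$, it is because the rotations equidistribute. So projections separate traces, and both limits have real rank zero by [BBEK].

The maps on $K_0$ are the $N_i$. The maps on $K_1$ are the identity for $\mu_i$, and $N_i$ for $\mu_i'$. In both systems, therefore, the first stage maps isomorphically onto the K-theory of the limit. By (F6), both limits are isomorphic to $Q$, with any prescribed identification of the $K_1$-groups.

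**Step 2: $\mathcal P$ contains every $\begin{pmatrix}a&0\\c&1\end{pmatrix}$.** We use the first model, tensored with $C(X)$.

Consider finitely supported families $v=(v_y)_{y\in Y}$ of classes in $K^0(X\times Y)$. Put
$$v_*(w)=w+\sum_y w|_{X\times\{y\}}\cdot v_y\quad(w\in K^*(X\times Y)),\qquad (v'v)_y=v'_y+v'_*(v_y).$$
Each $v_*$ is $R$-linear, and so $(v'v)_*=v'_*v_*$. It follows that the product is associative, with the zero family as identity. The families with $v_*$ invertible form a group, in which $(v^{-1})_y=-v_*^{-1}(v_y)$.

Products and inverses introduce no new points of support. Replacing every $v_y$ by its rank on each component is compatible with the product.

Call $v$ *large* if each nonzero $v_y$ has rank at least $\nu+1=\dim(X\times Y)$ on every component. By the stable range theorem for vector bundles, each nonzero $v_y$ is then the class of a bundle $V_y$, unique up to isomorphism. So a large family defines a nondegenerate $C(X)$-linear endomorphism of $C(X\times Y)\otimes\mathcal K$,
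$$\mu_v(f)=f\oplus\bigoplus_y f(\cdot,y)\otimes1_{V_y}.$$
Here we have trivialised the Hilbert bundle $\ell^2\otimes(\mathbb C\oplus\bigoplus V_y)$, so $\mu_v$ is defined up to conjugation by a unitary multiplier. It induces $v_*$ on K-theory. If $v$ and $v'$ are large, then so is $v'v$, and substitution shows that $\mu_{v'}\mu_v$ is unitarily equivalent to $\mu_{v'v}$.

The connecting map $\mu_i$ comes from a large invertible family $n_i$ of trivial bundles. Its support is $\Sigma_i=\{(\zeta,k):\zeta^{2^i}=1\}$, and these sets increase with $i$.

The given matrix equals $s_*$ for a family $s$ of rank zero supported at the points $(1,k)$. Namely, let $s_{(1,k)}$ be the image of the $k$-th basis vector of $K^0(Y)$ minus that vector. Define
$$s_1=s,\qquad s_{i+1}=n_is_i^{-1}n_i^{-1},\qquad v_i=n_is_i.$$
Each $s_i$ has rank zero and support in $\Sigma_i$. Thus $v_i$ has the same support and ranks as $n_i$, and is large. Moreover,
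$$v_{i+1}v_i=n_{i+1}n_i.$$

Adjust the maps $\beta_i=\mu_{v_i}$ successively by unitary multipliers so that $\beta_{i+1}\beta_i=\mu_{i+1}\mu_i$ exactly. Regard $\beta_i$ as a map from stage $i$ to stage $i+1$. The odd-indexed maps and the even-indexed maps then define mutually inverse $C(X)$-linear automorphisms of the limit $C(X,Q)$. The first induces $s_*$, because $v_1=n_1s$.

**Step 3: $\mathcal P$ contains every $\begin{pmatrix}1&b\\0&1\end{pmatrix}$.** The matrices $b$ that occur form an additive group.

Use the second model. For a continuous map $h:X\to\mathbb T$, the rotation $(x,z,j)\mapsto(x,h(x)z,j)$ commutes with the connecting maps. It therefore defines an automorphism of $C(X,Q)$. On K-theory it fixes $M_0$, and it adds $[h]$ times the $j$-th generator of $K^0(Y)$ to the $j$-th generator of $K^1(Y)$.

The identification of the $K_1$-groups was arbitrary, so we obtain $b=[h]w$ for every $w\in GL_r(\mathbb Z)$. These $w$ generate $M_r(\mathbb Z)$ additively. Hence every $b$ of degree one occurs.

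By Step 2 we may conjugate by $\operatorname{diag}(1+\xi,1)$ for $\xi\in I^{\rm even}$. This shows that if $b$ occurs, then so does $\xi b$. So every odd $b$ occurs.

**Step 4: generation.** We have
$$\begin{pmatrix}a&b\\c&a'\end{pmatrix}=\begin{pmatrix}1&ba'^{-1}\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&a'\end{pmatrix}\begin{pmatrix}a-ba'^{-1}c&0\\a'^{-1}c&1\end{pmatrix}.$$
By Steps 2 and 3, the left side lies in $\mathcal P$ exactly when $\operatorname{diag}(1,a')$ does. Apply this to
$$\begin{pmatrix}1&0\\c&1\end{pmatrix}\begin{pmatrix}1&b\\0&1\end{pmatrix}=\begin{pmatrix}1&b\\c&1+cb\end{pmatrix}\in\mathcal P.$$
We get $\operatorname{diag}(1,1+cb)\in\mathcal P$ for all odd $b,c$.

The matrices $1+cb$ include $1\pm\xi E_{jk}$ for every matrix unit $E_{jk}$ and every monomial $\xi$ of positive even degree. These generate $1+M_r(I^{\rm even})$, as one sees by cancelling the terms of lowest positive degree repeatedly. So $\mathcal P$ is the whole group. ∎

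## 7. Proof of Theorem D

The defining relations show that $A_\theta^{\rm op}\cong A_{-\theta}$.

**The five-dimensional example.** Suppose $x\in\mathbb Z^5$ and $\theta x\in\mathbb Z^5$. Rows four and five force $x_4=x_5=0$, $3^6\mid x_1$ and $3^4\mid x_2$. The other rows then amount to $3^2\mid x_3$. Thus
$$H_{\pm\theta}=H:=3^6\mathbb Z\oplus3^4\mathbb Z\oplus3^2\mathbb Z,\qquad S_{\pm\theta}=\mathbb Z^3.$$

Suppose $A_{-\theta}\cong A_\theta$. By Lemma 5.2 there is $\varphi\in GL_3(\mathbb Z)$ with $\varphi H=H$ and
$$\sum_{1\le i<j\le3}\theta_{ij}(\varphi_{ia}\varphi_{jb}-\varphi_{ib}\varphi_{ja})\equiv-\theta_{ab}\pmod{\mathbb Z}\qquad(1\le a<b\le3).$$
The condition $\varphi H=H$ gives $9\mid\varphi_{12}$, $9\mid\varphi_{23}$ and $81\mid\varphi_{13}$.

Multiply the congruences for $(a,b)=(1,2),(1,3),(2,3)$ by $27,9,3$ respectively. By these divisibilities, all terms become integers, and reduction modulo $3$ leaves
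$$\varphi_{11}\varphi_{22}\equiv\varphi_{11}\varphi_{33}\equiv\varphi_{22}\varphi_{33}\equiv-1\pmod3.$$
Hence $(\varphi_{11}\varphi_{22}\varphi_{33})^2\equiv-1\pmod 3$, which is impossible.

**Dimension at most four.** A rational $\theta$ is $GL_n(\mathbb Z)$-congruent to a direct sum of $2\times2$ blocks and a zero matrix. Swapping the two coordinates of each block turns it into its negative. So assume $\theta$ is not rational. Then $\nu\le2$ by (F4).

Let $\sigma$ multiply $\Lambda^j\mathbb C^n$ by $(-1)^{j(j-1)/2}$. Then $\sigma L_\theta=L_{-\theta}$ and $\sigma(h\wedge\omega)=(-1)^{|\omega|}h\wedge\sigma\omega$.

It suffices to find $\varphi\in GL(H_\theta)$ and an even automorphism $J$ of $K_*(A_\theta)=R\otimes M$ that preserves the unit class and the trace and satisfies
$$J(h\omega)=(-1)^{|\omega|}\varphi(h)J\omega.$$
Theorem C then applies to $T=\sigma J$.

Since the module is free, this rule defines $J$ once we choose $\varphi$ and an even automorphism $J|_M$ of $M$. Take $J$ to be the identity on $M_0$, so that the trace is preserved.

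If $\nu\le1$, take $\varphi=-1$ and $J|_{M_1}=1$. Then $J$ fixes every even element, including the unit class.

If $\nu=2$, the Smith normal form gives a basis $h_1,h_2$ of $H_\theta$ and a basis $m_1,\dots,m_r$ of $M_1$ in which the unit class is
$$u_0+k_1h_1m_1+k_2h_2m_2+h_1h_2u_2,\qquad u_0,u_2\in M_0,\quad k_1,k_2\in\mathbb Z.$$
Take $\varphi h_1=-h_1$ and $\varphi h_2=h_2$. Let $J$ change the sign of $m_2$ and fix the other $m_j$. Then $J$ fixes each of the four terms. ∎
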